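# Logarithmic Approximation for Edit Distance in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that approximates the edit distance between two strings of length $n$ within a factor $O(\log n)$ in $O(n)$ time. Andoni, Krauthgamer and Onak obtained a factor $(\log n)^{O(1/\varepsilon)}$ in time $n^{1+\varepsilon}$. Later algorithms reduced the factor, but kept an $n^{\varepsilon}$ or $n^{o(1)}$ overhead in time. The best factor previously known in linear time, or even in time $n\,\mathrm{polylog}\,n$, was $2^{\tilde O(\sqrt{\log n})}$.

The algorithm rests on two further results. One is a nearest neighbor data structure for strings of length $d$ with approximation $O(\log d)$, polynomial preprocessing and sublinear query time. The other is a sampling procedure for the asymmetric query model that loses only a constant factor per level of recursion. Together they solve the gap problem, with a logarithmic gap, in truly sublinear time for every polynomially large threshold.

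## 1 Introduction

The edit distance $\mathrm{ed}(x,y)$ is the least number of insertions, deletions and substitutions that turn $x$ into $y$. Dynamic programming computes it in quadratic time, and a strongly subquadratic exact algorithm would refute the Strong Exponential Time Hypothesis [BI15]. It is therefore natural to ask how well it can be approximated in the time needed to read the input.

For linear and quasi-linear time, the factor fell from $\sqrt n$ [LV88, LMS98] to $n^{3/7}$ [BJKK04] and then to $n^{1/3+o(1)}$ [BES06]. Stronger guarantees came with a larger running time. Andoni and Onak [AO09] reached $2^{\tilde O(\sqrt{\log n})}$ in time $n^{1+o(1)}$. Andoni, Krauthgamer and Onak [AKO10] reached $(\log n)^{O(1/\varepsilon)}$ in time $n^{1+\varepsilon}$. Following the subquadratic algorithm of [CDGKS18], Andoni and Nosatzki [AN20] obtained a constant factor in time $n^{1+\varepsilon}$. Recently, OpenAI [OAI26a] announced a $(1+\varepsilon)$-approximation in time $n^{1+o(1)}$.

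None of these last bounds is of the form $n\,\mathrm{polylog}\,n$. The overhead can be traded for accuracy [GKKS22], which gives a factor $2^{O(\sqrt{\log n\log\log n})}$ in linear time. This bound is stated explicitly, even for trees, in [HKNS26]. To our knowledge, no polylogarithmic approximation in time $n\,\mathrm{polylog}\,n$ was known.

### 1.1 Results

We work on a word RAM with $\Theta(\log n)$-bit words. Symbols are integers of magnitude $n^{O(1)}$.

**Theorem 1.1 (Main).** *There is a randomized algorithm that, given $x,y\in\Sigma^n$, runs in $O(n)$ time and with high probability outputs a number between $\mathrm{ed}(x,y)$ and $O(\log n)\cdot\mathrm{ed}(x,y)$.*

The running time is optimal, since telling distance $0$ from distance $1$ takes $\Omega(n)$ time. The theorem improves both parameters of the main theorem of [AKO10], and it improves the best linear-time factor exponentially. It is incomparable with [AN20, OAI26a], which are more accurate but slower.

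| Time | Factor | Reference |
|---|---|---|
| $n^{1+\varepsilon}$ | $(\log n)^{O(1/\varepsilon)}$ | [AKO10] |
| $n^{1+\varepsilon}$ | $O_\varepsilon(1)$ | [AN20] |
| $n^{1+o(1)}$ | $1+\varepsilon$ | [OAI26a] |
| $O(n)$ | $2^{O(\sqrt{\log n\log\log n})}$ | [GKKS22, HKNS26] |
| $O(n)$ | $O(\log n)$ | Theorem 1.1 |

Theorem 1.1 follows from a sublinear-time algorithm. The problem $\mathrm{Gap}(k,\alpha)$ asks to accept if $\mathrm{ed}(x,y)\le k$ and to reject if $\mathrm{ed}(x,y)>\alpha k$, with success probability at least $2/3$.

**Theorem 1.2 (Sublinear time).** *There is an absolute constant $\gamma>0$ with the following property. For every fixed $0<\varepsilon\le1/2$ there is $\alpha=O(\log n)$ such that, for all $1\le k\le n$, $\mathrm{Gap}(k,\alpha)$ can be solved in time $O(n^{1+\varepsilon}/k^{\gamma})$.*

Its proof has two ingredients.

**Theorem 1.3 (Nearest neighbor search).** *Fix $0<\varepsilon<1$. A set $P$ of $N$ strings of length $d\ge2$ can be preprocessed in time $N^{1+\varepsilon}d^{O(1/\varepsilon)}$ so that a query $q\in\Sigma^d$ is answered in expected time $N^{\varepsilon}d^{O(1/\varepsilon)}$. The answer is always a string $p^*\in P$ with*
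$$\mathrm{ed}(q,p^*)\le O(\varepsilon^{-1}\log d)\cdot\min_{p\in P}\mathrm{ed}(q,p).$$

In the *asymmetric query model* of [AKO10], the string $y$ is known and only accesses to $x$ are charged.

**Theorem 1.4 (Asymmetric queries).** *Let $8\le b\le n$ be a power of two. There is $\alpha=O(b\log_b n)$ such that $\mathrm{Gap}(k,\alpha)$ can be solved with $\beta\cdot(\log b)^{O(\log_b n)}$ non-adaptive queries to $x$, where $\beta=n/(\alpha k)\ge 1$.*

### 1.2 Connections to Other Models

**Sublinear time.** For subpolynomial gaps, truly sublinear time was known only for small thresholds [BCFN22a, BCFK24]. The latter paper achieves time $O(n/k+k^{2+o(1)})$ and raises the question of larger $k$. Theorem 1.2 covers every $k\ge n^{\Omega(1)}$.

**Nearest neighbor search.** With polynomial space, the best factor we know of was $2^{O(\sqrt{\log d\log\log d})}$, from the embedding into $\ell_1$ of Ostrovsky and Rabani [OR07]. According to [OAI26b], no such embedding can do substantially better. Other data structures need space exponential in a power of $d$ [Ind04], or query time exponential in the search radius [McC21]. Nearest neighbor search is named as a future direction in [AKO10].

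**Asymmetric queries.** The upper bound of [AKO10] has $\log n$ in the base where Theorem 1.4 has $\log b$. For $b=(\log n)^{1/\varepsilon}$ we obtain $\beta\, n^{O(\varepsilon\log\log\log n/\log\log n)}$ queries, which is the bound asked for in that paper. For $\alpha<n^{1/3}$ and a suitable constant $\beta$, that paper also proves the lower bound
$$\Big(2+\Omega\big(\tfrac{\log\alpha}{\log\log n}\big)\Big)^{\Omega(\log n/(\log\alpha+\log\log n))}.$$
The query complexity is therefore $(\log\alpha)^{\Theta(\log n/\log\alpha)}$ whenever $2^{(\log\log n)^2}\le\alpha<n^{1/3}$.

### 1.3 Techniques

**Sampling.** From [AKO10] we take the $b$-ary decomposition of $x$, the independent penalized shifts of its blocks, and the idea of giving blocks random precisions. We replace its estimator with a telescoping one, in the manner of multilevel Monte Carlo [Gil08, RG15]. That method was applied to nested expectations in [SW23]. We measure error on the square-root scale, and we localize the union bound over shifts. The arity $b$ can then be a constant.

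**Nearest neighbors.** Each block of a data string receives a proxy from a small dictionary. Proxies of longer blocks are concatenations of proxies of shorter ones, thinned by random sampling. The thinning is analyzed with the "bunch" argument of Thorup and Zwick [TZ05], and it resembles the dense/sparse distinction of [CDGKS18]. The new point is that every comparison uses the true edit distance to a proxy. As a result, the errors of different levels add rather than multiply.

**Combining the two.** We run the sampler twice, exchanging the roles of the strings. Splitting a shift between the two strings goes back to [BEK+03] and is also used in [GKKS22]. The inner run solves a problem with one-sided preprocessing, a setting studied in [GRS20, BCFN22b].

### 1.4 Future Directions

The statement one would most like is a *constant* factor in linear time, and we do not prove it. Our algorithm pays a constant multiple of the distance at each level of two trees, the sampling tree and the proxy tree. Both losses would have to be removed. We also do not optimize $\gamma$.

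## 2 Outline of the Results

Consider the threshold $k$. The sampler of [AKO10] selects about $n^{1+\varepsilon}/k$ blocks of one string and compares each with about $k$ shifts of the other. This costs $n^{1+\varepsilon}$. A saving of any fixed power of $k$ would therefore give sublinear time for $k\ge\sqrt n$. Smaller distances can already be computed exactly in linear time.

To obtain the saving, we stop the recursion at blocks of length $d=k^{\Theta(1)}$. Theorem 1.3 lets us compare such a block with many windows of the other string at constant amortized cost per window. This saves a factor of about $d$.

Preprocessing all windows would cost $n\cdot\mathrm{poly}(d)$, which is too much. So an outer run of the sampler first selects pieces of $x$ of total length about $n/k^{\Omega(1)}$, and only these pieces are preprocessed. An inner run then compares each piece with many windows of $y$, by sampling from the windows. The approximation factors of the three stages add up to $O(\log n)$.

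**Notation.** Logarithms are binary, $a_+=\max\{a,0\}$, and $\tilde O$ hides powers of $\log n$. Powers of two may have negative exponents. We use two standard facts. Edit distance is subadditive under concatenation. Conversely, if $x$ is cut into pieces, an optimal alignment cuts $y$ into corresponding pieces whose distances sum to $\mathrm{ed}(x,y)$, and these cuts can be chosen consistently for nested partitions.

## 3 Fast Algorithms via Sampling

We first describe the quantities to be estimated, then the sampler, and finally its fast implementation.

### 3.1 The Tree and Its Two Targets

Let $b\ge8$ be a power of two, and let $x,y$ have length $m=b^h$. This can be arranged by appending the same blanks to both strings, which preserves their distance. Extend $y$ by blanks in both directions.

The *tree* has root $[0,m)$, and each interval of length greater than one is split into $b$ equal children. Write $|v|$ for the length of a node and $\mathrm{ht}(v)$ for its height. A *shift* is an integer $s$ with $|s|\le k$.

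The lower target is
$$D(v,s)=\mathrm{ed}(x[v],\,y[v+s]).$$
With $u$ ranging over the children of $v$, it satisfies
$$D(v,s)\le|v|,\qquad D(v,s)\le\sum_uD(u,s),\qquad|D(v,s)-D(v,s')|\le2|s-s'|.\tag{1}$$

Suppose that $\mathrm{ed}(x,y)\le k$, and fix an optimal alignment. It assigns to each node $v$ a piece $y_v$ of $y$. Let $c_v=\mathrm{ed}(x[v],y_v)$, and let $s_v$ be the starting position of $y_v$ minus that of $v$. The length of a piece differs from the length of its node by at most its cost. Hence
$$|s_v|\le k,\qquad\sum_uc_u=c_v,\qquad|s_u-s_v|\le c_v,\qquad D(v,s_v)\le2c_v.\tag{2}$$
For a parameter $\alpha_0\ge1$, the upper target is
$$A(v,s)=\big(2\alpha_0+128\,b\,\mathrm{ht}(v)\big)c_v+128\,|s-s_v|.$$
If $\mathrm{ed}(x,y)>k$, put $A=\infty$. Otherwise (2) gives
$$\sum_uA(u,s)\le A(v,s_v)+128\,b\,|s-s_v|.\tag{3}$$

**Definition 3.1.** A number $Z\ge0$ is a *$\rho$-approximator for $(a,a')$* if $\sqrt a-\sqrt\rho\le Z\le\sqrt{a'}$.

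For a power of two $t$, let $G_t$ be the set of shifts that are multiples of $t$. Rounding towards zero shows that every shift is within $t$ of $G_t$.

### 3.2 Sampling Algorithm

#### 3.2.1 Description

The procedure $\mathrm{Est}(v,\rho)$ takes a node $v$ and a *precision* $\rho$, which is a power of two. It returns a function $Z$ on shifts.

The procedure is parametrized by a *stopping rule* that depends only on $(v,\rho)$ and stops at all leaves. A stopped call uses an *oracle*. Let $t$ be the largest power of two that is at most $\rho/(20\alpha_0)$. The oracle supplies numbers $\Delta(s')$ such that, with probability at least $1-b^{-3}$,
$$D(v,s')\le\Delta(s')\le\alpha_0\big(D(v,s')+t\big)\quad\text{for all }s'\in G_t.\tag{4}$$
The oracle must either be always correct or use independent randomness in different calls.

Let $J=\log b$, and let $\Gamma$ be the least power of two that is at least $400J^2$.

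**Procedure $\mathrm{Sum}(v,\eta)$.** Put $\rho_j=2^{-j}\eta/\Gamma$ for $0\le j\le J$.

1. For each child $u$, independently draw $j_u\in\{0,\dots,J\}$ with $\Pr[j_u\ge j]=2^{-j}$. Call $Z_{u,j}=\mathrm{Est}(u,\rho_j)$ for all $j\le j_u$.
2. Define, pointwise in the shift, $g_{u,0}=Z_{u,0}$ and
$$g_{u,j}=\min\big\{g_{u,j-1}+\sqrt{\rho_{j-1}},\ \max\{g_{u,j-1},Z_{u,j}\}\big\}.$$
3. Return $(\sqrt Y-9J\sqrt{\rho_0})_+$, where
$$Y=\sum_u\Big(g_{u,0}^2+\sum_{j=1}^{j_u}2^j\big(g_{u,j}^2-g_{u,j-1}^2\big)\Big).$$

**Procedure $\mathrm{Est}(v,\rho)$.**

1. If $\rho\ge|v|$, return $Z\equiv0$. Such a call is *trivial*.
2. If the call is stopped, put $X(s)=\min_{s'\in G_t}\big(\Delta(s')+2|s-s'|\big)$.
3. If it is not stopped, put $\eta=2^{-14}\rho$ and do the following.
   - For each $i\ge0$ with $4^i\eta<|v|$, make $30(i+1)J$ independent runs of $\mathrm{Sum}(v,4^i\eta)$ and take their pointwise median. Let $F$ be the pointwise maximum of these medians. Store $F$ on $G_{\eta/(8b)}$.
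   - A *scale* is a number $\sigma\in\{\eta,2\eta,4\eta,\dots\}$. An *option for $s$* is a pair $(\sigma,s')$ with $s'\in G_{\sigma/(8b)}$ and $|s'-s|\le\sigma$. It is *admissible* if $F(s')\sqrt\eta\le\sigma$.
   - Let $X(s)$ be the minimum of $F(s')^2+16\sigma$ over admissible options.
4. Return $Z(s)=\min\big\{\sqrt{|v|},\ (\sqrt{X(s)}-\sqrt\rho)_+\big\}$.

#### 3.2.2 Correctness

**Lemma 3.2.** *For every call $\mathrm{Est}(v,\rho)$ and every fixed shift $s$, with probability at least $1-b^{-3}$, the value $Z(s)$ is a $\rho$-approximator for $(D(v,s),A(v,s))$.*

The proof is by induction on the height of $v$. We begin with the analysis of $\mathrm{Sum}$.

**Claim 3.3.** *Assume Lemma 3.2 for the children of $v$, and fix a shift $s$. With probability at least $0.8$, the value of $\mathrm{Sum}(v,\eta)$ at $s$ is an $\eta$-approximator for $\big(D(v,s),\sum_uA(u,s)\big)$.*

*Proof.* Imagine that all $b(J+1)$ calls $\mathrm{Est}(u,\rho_j)$ are executed, independently of the variables $j_u$. They are all correct at $s$ except with probability $(J+1)/b^2<0.1$. Condition on correct outcomes.

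Induction on $j$ gives
$$\sqrt{D(u,s)}-\sqrt{\rho_j}\le g_{u,j}\le\sqrt{A(u,s)}.$$
Indeed, $g_{u,j-1}+\sqrt{\rho_{j-1}}\ge\sqrt{D(u,s)}$, so the outer minimum in the definition of $g_{u,j}$ cannot violate the lower bound.

The sum defining $Y$ telescopes in expectation, so $\mathbb EY=S:=\sum_ug_{u,J}^2$. We have $b\rho_J=\rho_0$. The triangle inequality in $\ell_2^b$ and (1) therefore give
$$\sqrt{D(v,s)}-\sqrt{\rho_0}\le\sqrt S\le\Big(\sum_uA(u,s)\Big)^{1/2}.$$

Next, $0\le g_{u,j}^2-g_{u,j-1}^2\le2g_{u,J}\sqrt{\rho_{j-1}}$. For fixed $j\ge1$, the terms of $Y$ with index $j$ are independent. Their sum has variance at most
$$\sum_u2^j\cdot4g_{u,J}^2\,\rho_{j-1}=8\rho_0S.$$
So the standard deviation of $Y$ is at most $J\sqrt{8\rho_0S}$. By Chebyshev's inequality, $|Y-S|\le9J\sqrt{\rho_0S}$ except with probability $8/81<0.1$. In that case $|\sqrt Y-\sqrt S|\le9J\sqrt{\rho_0}$.

The output then lies between $\sqrt S-18J\sqrt{\rho_0}$ and $\sqrt S$. Finally, $(18J+1)\sqrt{\rho_0}\le\sqrt\eta$. ∎

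*Proof of Lemma 3.2.* Trivial calls are correct because $D(v,s)\le|v|$. For the other calls it suffices to show that, with probability at least $1-b^{-3}$,
$$\sqrt{D(v,s)}\le\sqrt{X(s)}\le\sqrt{A(v,s)}+\tfrac12\sqrt\rho.\tag{5}$$
In proving the upper bound we may assume that $A$ is finite.

**Stopped calls.** The lower bound follows from (1) and (4). For the upper bound, choose $s'\in G_t$ within $t$ of $s_v$. Then $D(v,s')\le2c_v+2t$, and so
$$X(s)\le2\alpha_0c_v+3\alpha_0t+2|s-s_v|+2t\le A(v,s)+\rho/4.$$

**Calls that are not stopped.** By Claim 3.3 and Hoeffding's inequality, the $i$-th median is wrong at a fixed shift with probability at most $b^{-6(i+1)}$. Hence, for every fixed $s'$ and every $i\ge0$,
$$\Pr\Big[F(s')^2>\sum_uA(u,s')\Big]\le2b^{-6},\tag{6}$$
$$\Pr\Big[F(s')<\sqrt{D(v,s')}-2^i\sqrt\eta\Big]\le b^{-6(i+1)}.\tag{7}$$
If $4^i\eta\ge|v|$, then (7) holds trivially.

From now on we measure costs and shifts in units of $\eta$, and $F$ in units of $\sqrt\eta$. The scales become $1,2,4,\dots$. Admissibility reads $F(s')\le\sigma$, and $\frac12\sqrt\rho=64$.

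*Upper bound.* Put $B=A(v,s_v)$. Let $\sigma$ be the least scale that is at least $\max\{2|s-s_v|,\,2\sqrt B,\,32\}$. Choose $s'\in G_{\sigma/(8b)}$ within $\sigma/(8b)$ of $s_v$. Then $(\sigma,s')$ is an option for $s$. By (3) and (6), except with probability $2b^{-6}$,
$$F(s')^2\le B+16\sigma\le\sigma^2,$$
so this option is admissible. Since $\sigma\le4|s-s_v|+4\sqrt B+64$, we get
$$X(s)\le B+32\sigma\le A(v,s)+128\sqrt{A(v,s)}+2048\le\big(\sqrt{A(v,s)}+64\big)^2.$$

*Lower bound.* Put $r=\sqrt{D(v,s)}$. We show that every admissible option has value at least $r^2$. This is clear if $16\sigma\ge r^2$. So consider only scales $\sigma<r^2/16$, which forces $r>4$. By (1), every option of scale $\sigma$ satisfies
$$\sqrt{D(v,s')}\ge r':=\sqrt{r^2-2\sigma}\ge0.9r.$$
Each scale has at most $17b$ options. There are two cases.

- *Scales $\sigma\le r/4$.* Choose $i$ with $2^i\le r/2<2^{i+1}$. There are at most $i$ such scales. By (7), except with probability $b^{-6(i+1)}$, a given option has $F(s')\ge0.4r>\sigma$ and is not admissible. The total failure probability is at most $17b\cdot i\,b^{-6(i+1)}\le17b^{-5}$.

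- *Scales $\sigma>r/4$.* Choose $i\ge0$ with $2^i\le4\sigma/r<2^{i+1}$. Different scales give different $i$. By (7), except with probability $b^{-6(i+1)}$, a given option has $F(s')\ge r'-4\sigma/r$. Then $F(s')^2\ge r'^2-8\sigma\ge r^2-10\sigma$, so its value is at least $r^2$. The total failure probability is at most $34b^{-5}$.

Altogether, (5) fails with probability at most $52b^{-5}\le b^{-3}$. ∎

#### 3.2.3 The Gap Test and Its Cost

Put $\bar\alpha=2\alpha_0+128bh$, and let $\rho^*$ be the largest power of two that is at most $\bar\alpha k$. The *gap test* calls $\mathrm{Est}(\text{root},\rho^*)$ and accepts if and only if $Z(0)^2\le\bar\alpha k$.

The *weight* of a nontrivial call $\mathrm{Est}(v,\rho)$ is $|v|/\rho$, which exceeds $1$. Trivial calls have weight zero, and their cost is charged to the caller.

**Lemma 3.4.** *The gap test solves $\mathrm{Gap}(k,4\bar\alpha)$. Its calls do not depend on the strings or on the oracle's answers. There is $C=O(\log^4b)$ such that the expected total weight of the calls at a node $v$ of depth $j$ is at most $C^j|v|/\rho^*$.*

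*Proof.* Suppose that the root call is correct at shift $0$. If $\mathrm{ed}(x,y)\le k$, then $Z(0)^2\le A(\text{root},0)\le\bar\alpha k$. If $\mathrm{ed}(x,y)>4\bar\alpha k$, then $Z(0)>2\sqrt{\bar\alpha k}-\sqrt{\rho^*}\ge\sqrt{\bar\alpha k}$.

The calls are determined by the variables $j_u$. A run of $\mathrm{Sum}(v,\eta)$ places on a child $u$ an expected weight of at most
$$\sum_{j=0}^J2^{-j}|u|/\rho_j=(J+1)\,\Gamma\,|u|/\eta.$$
So a call $\mathrm{Est}(v,\rho)$ places on $u$ an expected weight of at most
$$\sum_{i\ge0}30(i+1)J\cdot(J+1)\Gamma\cdot\frac{2^{14}|u|}{4^i\rho}\le C\,\frac{|u|}{\rho}.$$
The bound follows by induction on the depth. ∎

*Proof of Theorem 1.4.* Stop only at the leaves. A stopped call reads one symbol of $x$ and computes $D$ exactly, so $\alpha_0=1$. Put $\alpha=4\bar\alpha$. The number of reads is at most the total weight at the $n$ leaves that are not padding. Its expectation is at most $nC^h/\rho^*=O(\beta C^h)$, where $h=\lceil\log_bn\rceil$. Markov's inequality turns this into a worst-case bound. ∎

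### 3.3 Linear-Time Algorithm

In this subsection $b$ is a constant and $k\ge1$. Write $H=\lceil\log_bn\rceil$.

The precision decreases by at most a constant factor per level, so $\rho\ge n^{-O(1)}$ throughout. All returned values are polynomially bounded, so only $O(\log n)$ scales need to be examined. The slack in Claim 3.3 and in (5) allows arithmetic with $O(\log n)$ bits.

A returned function can thus be evaluated at any shift in time $\tilde O(1)$. For a stopped call, this uses two preliminary sweeps over $G_t$. We record the resulting costs.

- Apart from recursion and the oracle, a call takes time $\tilde O(1+k/\rho)$.
- By Lemma 3.4, a gap test on strings of length $m\le b^H$ has expected total weight $\tilde O(C^Hm/k)$.

The innermost oracle comes from Theorem 1.3, which is proved in Section 4.

**Corollary 3.5.** *There is an integer constant $\kappa$ with the following property. Any set $P$ of at most $d^\kappa$ strings of length $d\ge2$ can be preprocessed in time $d^{O(1)}$. Given $q\in\Sigma^d$, one can then compute in expected time $O(d^\kappa)$ numbers $\Delta(p)$, for all $p\in P$, that always satisfy*
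$$\mathrm{ed}(q,p)\le\Delta(p)\le O(\log d)\cdot\mathrm{ed}(q,p).$$

*Proof.* With $\varepsilon=1/2$, Theorem 1.3 has query time $O(\sqrt N d^{c})$ for some integer $c\ge2$. Take $\kappa=2c$, and also store all distances within $P$. Given the answer $p^*$, output $\Delta(p)=\mathrm{ed}(q,p^*)+\mathrm{ed}(p^*,p)$. This lies between $\mathrm{ed}(q,p)$ and $\mathrm{ed}(q,p)+2\,\mathrm{ed}(q,p^*)$. ∎

**Lemma 3.6 (One-sided preprocessing).** *There are an absolute constant $\lambda\ge1$ and a factor $\alpha_1=O(\log n)$ with the following property. Let $d\ge b$ and $m$ be powers of $b$ with $d^{\kappa+1}\le m\le b^H$. A string $f\in\Sigma^m$ can be preprocessed in time $O(md^\lambda)$. Given random access to $f'\in\Sigma^m$, one can then compute in expected time $\tilde O(C^Hm/d)$ a number $\Delta$ that, with probability at least $1-n^{-3}$, satisfies*
$$\mathrm{ed}(f,f')\le\Delta\le\alpha_1\big(\mathrm{ed}(f,f')+d^{\kappa+1}\big).$$

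*Proof.* Extend $f$ by blanks. For each power of two $t'\in[1,d]$, list the length-$d$ windows of $f$ that start at multiples of $t'$ in $[-m,2m]$. Cut the list into consecutive batches of $d^\kappa$ windows, and apply Corollary 3.5 to every batch. This takes time $md^{O(1)}$.

Given $f'$, consider each power of two $k'\in[d^{\kappa+1},m]$. Run the gap test with threshold $k'$, with the tree built on $f'$ and the shifts taken in $f$. Stop at nodes of length $d$.

Consider a nontrivial stopped call $(v,\rho)$. It has $t<\rho<d$. The node $v$ starts at a multiple of $d$, so the windows $f[v+s']$ for $s'\in G_t$ are consecutive in the list for $t'=\max\{t,1\}$. We query $f'[v]$ against the batches that contain them. This oracle always satisfies (4) with $\alpha_0=O(\log d)$. Its expected time is
$$O(|G_t|+d^\kappa)=\tilde O(k'/\rho+k'/d)=\frac{|v|}{\rho}\cdot\tilde O(k'/d).$$
A call that is not stopped has $|v|>d$. Its own cost $\tilde O(1+k'/\rho)$ therefore obeys the same bound. Multiplying $\tilde O(k'/d)$ by the expected total weight shows that the test takes expected time $\tilde O(C^Hm/d)$.

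Amplify each test by taking a majority of $O(\log n)$ runs. Output $4\bar\alpha k'$ for the least accepted $k'$, where $\bar\alpha=O(\log n)$. If all tests are correct, then the output is at least $\mathrm{ed}(f,f')$, and $k'\le\max\{2\,\mathrm{ed}(f,f'),d^{\kappa+1}\}$. ∎

We use the following exact algorithm for small distances. Linear-time suffix trees for integer alphabets [Far97] make it valid in our model.

**Fact 3.7** ([LV88, LMS98]). *In time $O(n+k^2)$ one can decide whether $\mathrm{ed}(x,y)\le k$ and, if so, compute $\mathrm{ed}(x,y)$.*

*Proof of Theorem 1.2.* Put $\gamma=1/(\kappa+\lambda+2)$. Since $C=O(\log^4b)$, we can fix a constant $b$ such that $C^{2H}=O(n^{\varepsilon/2})$. If $k\le n^\varepsilon$, Fact 3.7 suffices. So assume that $k>n^\varepsilon$ and that $n$ is large.

Let $d$ be the largest power of $b$ that is at most $k^\gamma$, and put
$$\rho_1=40\cdot2^{14}\,\Gamma b\,\alpha_1d^{\kappa+1}=O(d^{\kappa+1}\log n).$$
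Then $\rho_1<k\le\rho^*$. Run the gap test on $x,y$ with $\alpha_0=\alpha_1$, stopping whenever $\rho\le\rho_1$. Every nontrivial call at a leaf is stopped, since it has $\rho<1$. The padding is never written out.

*The oracle.* A stopped call $(v,\rho)$ is made by a call of precision greater than $\rho_1$. Hence $\rho\ge\rho_1/(2^{14}\Gamma b)$. If the call is nontrivial, then
$$|v|>t\ge\rho/(40\alpha_1)\ge d^{\kappa+1}.$$
Preprocess $x[v]$ by Lemma 3.6, with fresh randomness, and query it with $y[v+s']$ for every $s'\in G_t$. By a union bound, (4) holds with probability at least $1-b^{-3}$. So the test solves $\mathrm{Gap}(k,\alpha)$ with
$$\alpha=4(2\alpha_1+128bH)=O(\log n).$$

*The running time.* We bound each cost in terms of the weight $W=|v|/\rho$ of the call that incurs it.

- Preprocessing in a stopped call costs $O(|v|d^\lambda)\le W\cdot O(\rho_1d^\lambda)=W\cdot\tilde O(k/d)$, because $d^{\kappa+\lambda+2}\le k$.
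- The $\tilde O(k/\rho)$ queries of a stopped call cost $\tilde O(k/\rho)\cdot\tilde O(C^H|v|/d)=W\cdot\tilde O(C^Hk/d)$ in expectation.
- The remaining work of any call is $\tilde O(1+k/\rho)\le W\cdot\tilde O(k/d)$, because $\rho\ge d$ and $W>1$.

The expected total weight is $\tilde O(C^Hn/k)$. The expected time is therefore
$$\tilde O(C^{2H}n/d)=O(n^{1+\varepsilon}/k^\gamma).$$
Aborting after a large constant multiple of this time keeps the success probability above $2/3$. ∎

*Proof of Theorem 1.1.* Apply Fact 3.7 with $k=\lfloor\sqrt n\rfloor$. If it finds the distance, output it.

Otherwise $\mathrm{ed}(x,y)>\sqrt n$. For each power of two $k\in[\sqrt n,2n]$, take a majority of $O(\log n)$ runs of Theorem 1.2 with $\varepsilon=\gamma/4$. Thresholds $k>n$ are accepted outright. Output $\alpha k$ for the least accepted $k$.

With high probability all answers are correct. In that case every accepted $k$ has $\mathrm{ed}(x,y)\le\alpha k$, and some $k<2\,\mathrm{ed}(x,y)$ is accepted. This second stage takes time $\tilde O(n^{1-\gamma/4})=o(n)$. ∎

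## 4 Nearest Neighbor Search

This section proves Theorem 1.3, and it does not use Section 3. Put
$$\tau=\lceil3/\varepsilon\rceil,\qquad M=2\tau,\qquad R=2Md^3,\qquad K=R^\tau.$$
Fix a balanced binary tree of intervals over the $d$ positions. It has $L=\lceil\log d\rceil+1$ levels. For a node $w$, let $p_w$ be the block of $p$ on $w$.

### 4.1 The Data Structure

If $N\le K$, we store $P$ and answer queries by scanning it. Otherwise we process the tree bottom-up. At each node $w$, every $p\in P$ receives a *proxy* of length $|w|$. Along the way we form subsets of $P$ called *groups*. A group is *heavy* if it has more than $N/K$ members, and *light* otherwise.

**Leaves.** Group the strings by the symbol $p_w$. The proxy of $p$ is $p_w$ if its group is heavy, and a fixed dummy symbol otherwise.

**Internal nodes.** Initially, the proxy of $p$ is the concatenation of its final proxies at the two children. Let $S_0$ be the set of these initial proxies. For $i=1,\dots,M$, perform the following round.

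1. The group of $z\in S_{i-1}$ consists of the strings whose current proxy is $z$.
2. Let $S_i$ consist of all $z$ whose group is heavy, together with a uniformly random subset of $S_{i-1}$ of size $\lceil|S_{i-1}|/R\rceil$.
3. Replace the proxy of each $p$ by an element of $S_i$ that is closest to $p_w$ in edit distance.

For each $z$ in the final set $S_M$ of the root, store a closest string of $P$. Finally, build the whole structure recursively, with fresh randomness, on each nonempty light group. The recursion uses the full strings of the group.

Every node ends with at most $4K$ distinct proxies. This is clear at the leaves. At an internal node, $|S_0|\le16K^2$ by induction, and $|S_i|\le|S_{i-1}|/R+K+1$. Since $R^M=K^2$, we get $|S_M|\le16+2(K+1)\le4K$.

**Queries.** Given $q$, we *report* the following groups.

- At each leaf, report every light group whose symbol occurs in $q$.
- For each internal node, each round $i$, and each substring $q'$ of $q$ (including the empty one), report the group of every $z\in S_{i-1}$ with
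$$\mathrm{ed}(q',z)<\mathrm{ed}(q',S_i).$$
Here $\mathrm{ed}(q',S_i)$ is the distance to the closest element of $S_i$. Such a $z$ is not in $S_i$, so its group is light.

Search every nonempty reported group recursively. Among the results and the strings stored at the root, return one closest to $q$.

### 4.2 Approximation

**Lemma 4.1.** *If $p\in P$ belongs to no reported group, then its final proxy $z$ at the root satisfies $\mathrm{ed}(p,z)\le2ML\cdot\mathrm{ed}(p,q)$.*

*Proof.* An optimal alignment of $p$ with $q$ assigns a substring $q_w$ of $q$ to each node $w$. The costs $c_w=\mathrm{ed}(p_w,q_w)$ sum to at most $\mathrm{ed}(p,q)$ on each level. Let $e_w$ be the distance from $p_w$ to its final proxy at $w$.

At a leaf, either the group of $p$ is heavy and $e_w=0$, or the symbol $p_w$ does not occur in $q$. In the second case $e_w\le1\le c_w$.

At an internal node with children $w_1,w_2$, the initial proxy is within $e_{w_1}+e_{w_2}$ of $p_w$. Let $z$ be the proxy of $p$ before round $i$. Its group was not reported for $q'=q_w$, so $\mathrm{ed}(q_w,S_i)\le\mathrm{ed}(q_w,z)$. By the triangle inequality,
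$$\mathrm{ed}(p_w,S_i)\le c_w+\mathrm{ed}(q_w,S_i)\le c_w+\mathrm{ed}(q_w,z)\le2c_w+\mathrm{ed}(p_w,z).$$
Each round thus adds at most $2c_w$ to the distance from $p_w$ to its proxy, and
$$e_w\le e_{w_1}+e_{w_2}+2Mc_w.$$
Summing over the tree proves the lemma. ∎

We now show by induction on $N$ that the answer is a $(1+4ML)$-approximate nearest neighbor. Let $p$ be a true nearest neighbor of $q$.

If $p$ lies in a reported group, the recursive search of that group gives the bound. Otherwise let $z$ be the final proxy of $p$ at the root, and let $p'$ be the string stored for $z$. Since $\mathrm{ed}(z,p')\le\mathrm{ed}(z,p)$, Lemma 4.1 gives
$$\mathrm{ed}(q,p')\le\mathrm{ed}(q,p)+2\,\mathrm{ed}(p,z)\le(1+4ML)\,\mathrm{ed}(q,p).$$
Finally, $ML=O(\varepsilon^{-1}\log d)$.

### 4.3 Running Time

**Lemma 4.2.** *For every fixed $q$, the expected number of reported groups is at most $R^2$.*

*Proof.* Fix an internal node, a round $i$ and a substring $q'$, and condition on everything that precedes this round. Order $S_{i-1}$ by distance from $q'$. Every reported element precedes the first element of the random subset. If $r$ of $a$ elements are sampled, the expected number that precede the first sampled one is $(a-r)/(r+1)$. Here $r\ge a/R$, so this is at most $R$.

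There are at most $d$ internal nodes, $M$ rounds and $d^2$ substrings. The leaves report at most $d^2$ groups. The expected total is at most $Md^3R+d^2\le R^2$. ∎

Light groups have at most $N/K$ members, so the recursion has depth at most $\log_KN$. Apart from recursion, a query takes time $d^{O(\tau)}\log N$, because every set $S_i$ has at most $16K^2$ elements. By Lemma 4.2, the expected query time is at most
$$R^{2\log_KN}\,d^{O(\tau)}\log N=N^{2/\tau}d^{O(\tau)}\log N.$$

Apart from recursion, preprocessing takes time $d^{O(\tau)}\log N$ per string. Each string lies in at most $d(M+1)\le R$ groups. So the sets at depth $j$ of the recursion have total size at most $NR^j$, and preprocessing takes time $N^{1+1/\tau}d^{O(\tau)}\log N$.

Since $\tau\ge3/\varepsilon$, both bounds are as claimed. This completes the proof of Theorem 1.3. ∎
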